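\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{cns}[equation]{Construction}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{notn}[equation]{Convention}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\ad}{\mathfrak{a}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
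\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\hAut}{hAut}

\title{Periods and free actions on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that each of $\OO(n)$, $\UU(n)$ and $\Sp(n)$ acts freely and smoothly on a product of $n$ spheres, and hence that every compact Lie group acts freely and smoothly on some product of spheres.
The actions are built from sections of representation spheres, which exist because certain invertible objects have non-zero period.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

\subsection{Spheres}

Let $\Gamma$ be a compact Lie group.
It acts freely on many closed manifolds but rarely on a sphere: a subgroup $\ZZ/p\times\ZZ/p$ is enough to rule that out.
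The next best thing is a product of spheres, and two candidates come to mind.
One is a product of unit spheres in representations.
This works for tori but fails for $\SO(3)$, all of whose non-zero representations contain a non-zero vector fixed by~$\SO(2)$.
The other is a unitary group $\UU(n)$ containing~$\Gamma$.
This is an iterated sphere bundle, but it is twisted as soon as $n\geq 3$.

Oliver~\cite{Oli79} took up the problem of which compact Lie groups act freely on products of spheres, and solved it for spheres of equal dimension.
There the obstruction is a subgroup isomorphic to~$\SO(3)$, which excludes all but finitely many simple Lie groups.
The obstruction disappears if the dimensions may differ, as the action of $\SO(3)$ on $\SO(4)/\SO(2)\cong S^2\times S^3$ through a suitable twisted identification shows in one case (see~\cite{RSY} for the dimensions that can occur for this group).
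This leaves the question:
\begin{quote}
\emph{Does every compact Lie group act freely on a product of spheres?}
\end{quote}
As far as we know it has remained open, even for finite complexes homotopy equivalent to such a product.
We answer it affirmatively, with the least possible number of spheres for the classical groups.

\begin{thrm}
\label{sta:intro}
Each of $\OO(n)$, $\UU(n)$, $\Sp(n)$, $\SO(n+1)$ and $\SU(n+1)$ acts freely and smoothly on a product of $n$ spheres with its standard smooth structure.
In particular, every compact Lie group acts freely, smoothly and homologically trivially on a product of spheres.
\end{thrm}

More generally, we show that any Stiefel manifold can be traded for a product of the same number of spheres without enlarging the isotropy groups (Theorem~\ref{sta:main}).

\subsection{Periods}

Our construction has a parallel in Gallauer's work on periods~\cite{Gal25}.
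The period of a tensor triangulated category is the order of $\Sigma\unit$ in its Picard group.
To control it locally for permutation modules over a finite group, Gallauer and Miller~\cite[Appendix~B]{Gal25} use a construction from~\cite{Mil25,GM26}.
They turn the inclusion of a fixed sphere $S^{V^H}\subseteq S^V$ into a \emph{global} section
\begin{equation}
\label{eq:section}
\Sigma^{\dim V^H}\unit\to S^V
\end{equation}
that is invertible on $H$-fixed points.
For this the Weyl group of $H$ has to act trivially on~$S^{V^H}$.
Their coefficients are homological, so that doubling~$V$ is enough.

We want such a section with coefficients in the sphere itself.
No multiple of~$V$ will then do in general.
However, suppose we work over a finite complex in which $H$ is a maximal isotropy group.
Then the Weyl group acts freely on the $H$-fixed points, and the invertible object $S^{V^H}$ has finite order modulo shifts.
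A multiple of~$V$ therefore does admit a section~\eqref{eq:section}.

With the section in hand we can remove the fixed sphere from $S(V)$, in a homotopical sense.
What remains is a family of spheres on which $H$ has no fixed points, and which is trivial once the action is forgotten.
So the isotropy goes down at the cost of one more sphere, and we may repeat.

\subsection{Earlier work}

For finite groups there is a large literature, much of it motivated by the question of Benson and Carlson~\cite{BC87} whether the number of spheres can be taken to be the rank.
Building actions one sphere at a time goes back to Adem and Smith~\cite{AS01}.

Two results are closest to ours.
Recall that a faithful representation has \emph{fixity}~$f$ if $f$ is the largest dimension of the fixed space of a non-identity element.
Adem, Davis and \"Unl\"u~\cite{ADU04} showed that a finite subgroup of~$\UU(n)$ of fixity~$f$ acts freely and smoothly on a product of $f+1$ spheres if $f=1$, and also for larger~$f$ when the group order is prime to~$(n-1)!$.
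\"Unl\"u and Yal\c{c}\i n~\cite{UY13a} removed these restrictions, at the price of acting on a finite complex that is only homotopy equivalent to such a product.
Corollary~\ref{sta:fixity} gives the smooth conclusion with no restriction, and for all compact Lie groups.
If one does not count the spheres, smooth homologically trivial free actions were known for finite solvable groups~\cite{UY13b}, and we recall J.\,F.\,Davis announcing them in lectures for all finite groups.

The fibres in our tower are the ones used in~\cite{UY13a}.
They are glued there by an obstruction theory which needs the homotopy groups of equivariant self-equivalences of linear spheres to be finite.
This fails for isotropy groups of positive dimension, and the sections~\eqref{eq:section} take its place.

To pass from complexes to manifolds we use equivariant thickening, as in~\cite{EL75,Paw89}.
Here a surgery obstruction appears on the most singular stratum, and we absorb it into Brieskorn singularities that the boundary does not see.
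Group actions on these singularities are classical~\cite{HM68}, and the parity condition they impose on us has a counterpart in the classification of multiaxial actions~\cite{CWY15}.

\subsection{Contents}

The first half of the article is homotopy theory.
Sections~\ref{sec:periods} and~\ref{sec:sections} produce the sections~\eqref{eq:section}, and Section~\ref{sec:desuspension} uses them to prove the theorem up to homotopy.
The second half makes the action smooth without spending another sphere.
We do surgery on one stratum in Section~\ref{sec:stratum} and thicken the others in Section~\ref{sec:thickening}.
The conclusions are drawn in Section~\ref{sec:free}.

\subsection{Conventions}

Manifolds and actions on them are smooth unless stated otherwise, and corners are rounded without comment.
The factors in a product of spheres have positive dimension.
A map is \emph{$t$-connected} if its homotopy fibres are $(t-1)$-connected.
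We write $S(V)$ and $D(V)$ for the unit sphere and disc in~$V$.

For a compact Lie group~$G$, a \emph{$G$-complex} is a finite $G$-CW complex~$X$, and $\dim X$ is its dimension as a space.
Its fixed sets have the homotopy type of finite complexes of dimension at most $\dim X$.
Compact $G$-manifolds are $G$-complexes~\cite{Ill83}.
The Borel construction is denoted by~$X_{hG}$.

\section{Periods of bundles\ldots}
\label{sec:periods}

In this section we record the finiteness statement that drives the construction.
Let $B$ be a space and let $\mathcal{K}(B)$ be the symmetric monoidal $\infty$-category of local systems of spectra on~$B$.
A real vector bundle $\xi$ on~$B$ gives an invertible object $S^\xi$ in $\mathcal{K}(B)$.

\begin{defn}
Let $\xi$ have rank~$r$.
Its \emph{period} $\per(\xi)\geq 0$ is the generator of the kernel of
\[
\ZZ\to\Pic(\mathcal{K}(B)),\qquad N\mapsto \Sigma^{-Nr}(S^\xi)^{\otimes N}.
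\]
\end{defn}

Thus $\per(\xi)$ divides $N>0$ precisely when $S(N\xi)$ is stably fibre homotopy trivial.
In classical terms, the period is the order of~$\xi$ in the $J$-group of Atiyah~\cite{Ati61}, to whom the lemma below is due.

\begin{exa}
The tautological line bundle on $\RR P^\infty$ has period~$0$, because all its positive multiples have non-trivial Stiefel--Whitney classes.
Had we used chain complexes instead of spectra, every bundle would have period $1$ or~$2$.
\end{exa}

\begin{lem}
\label{sta:period}
Let $B$ be a finite complex.
\begin{enumerate}[(a)]
\item Every vector bundle on $B$ has non-zero period.
\item A stably trivial fibration over~$B$ with fibre $S^{k-1}$ is fibre homotopy trivial if $k\geq\dim B+2$.
\end{enumerate}
\end{lem}
\begin{proof}
The classifying space for stable spherical fibrations has finite homotopy groups, by Serre's theorem.
Hence the group of homotopy classes of maps from~$B$ into it is finite, which gives~(a).
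The map from $B\hAut(S^{k-1})$ to this classifying space is $(k-1)$-connected, which gives~(b).
\end{proof}

\section{\ldots and sections of spheres}
\label{sec:sections}

We now bring in the group and construct our version of~\eqref{eq:section}.

\begin{notn}
\label{notn:groups}
Fix $\KK\in\{\RR,\CC,\HH\}$ and put $\delta=\dim_\RR\KK$.
Let $G_i$ be the group of linear isometries of~$\KK^i$, that is, $\OO(i)$, $\UU(i)$ or $\Sp(i)$.
Fix $n\geq1$, put $G=G_n$, and let $\gamma=\KK^n$ be its standard representation, viewed over~$\RR$.

For $0\leq i\leq n$ let $H_i\cong G_{n-i}$ be the pointwise stabilizer of $\KK^i\subseteq\KK^n$, and let $\gamma_i=(\KK^i)^\perp$ be its standard representation.
We have $\gamma^{H_i}=\KK^i$, and the normalizer of $H_i$ is $G_i\times H_i$.
On Lie algebras,
\begin{equation}
\label{eq:lie}
\mathfrak{g}/\mathfrak{h}_i\cong\mathfrak{g}_i\oplus\Hom_\KK(\KK^i,\gamma_i)
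\end{equation}
as representations of $G_i\times H_i$.
\end{notn}

\begin{defn}
A $G$-space has \emph{level $\geq j$} if each of its isotropy groups is conjugate to some $H_i$ with $i\geq j$.
\end{defn}

\begin{exa}
The isotropy group of a vector in $N\gamma$ is the pointwise stabilizer of the $\KK$-span of its $N$ components.
So $S(N\gamma)$ has level $\geq1$.
The Stiefel manifold $G/H_j$ has level $\geq j$.
Level $\geq n$ means that the action is free.
\end{exa}

\begin{cns}
\label{cns:stratum}
Let $X$ be a $G$-complex of level $\geq j$.
The group $G_j$ acts freely on $P=X^{H_j}$, with quotient a finite complex $B=P/G_j$.
The cells of type $H_j$ form the subcomplex
\[
GP=G\times_{G_j\times H_j}P\subseteq X,
\]
which we call the \emph{singular stratum}.
On $B$ we have the vector bundles
\[
F=P\times_{G_j}\KK^j,\qquad \ad=P\times_{G_j}\mathfrak{g}_j.
\]
We use the same letters for the bundles associated with any principal $G_j$-bundle.
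\end{cns}

\begin{prop}
\label{sta:section}
Let $1\leq j<n$ and let $X$ be a $G$-complex of level $\geq j$.
Let $N\geq \dim X+3$ be a multiple of $\per(F)$ and put $k=\delta Nj$.
There is a $G$-map
\[
\phi\colon X\times S^{k-1}\to S(N\gamma),
\]
with $G$ acting trivially on $S^{k-1}$, such that for each $x\in X$ the map $\phi_x\colon S^{k-1}\to S(N\gamma)^{G_x}$ is homotopic to a linear isometric embedding.
\end{prop}
\begin{proof}
By Lemma~\ref{sta:period} there is a fibre homotopy equivalence $B\times S^{k-1}\to S(NF)$.
This is the same as a $G_j$-map $P\times S^{k-1}\to S(N\KK^j)$ that has degree $\pm1$ at each point of~$P$.
It extends uniquely to a $G$-map on $GP\times S^{k-1}$.
A map of degree $\pm1$ is homotopic to an isometry, so the condition holds over~$GP$.

The remaining cells are of the form $G/H_i\times D^e$ with $i>j$ and $e\leq\dim X$.
The space $\Map(S^{k-1},S(N\KK^i))$ is $(\delta N(i-j)-1)$-connected.
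Hence $\phi$ extends over these cells, and at their points any two maps are homotopic.
\end{proof}

\begin{rmk}
Note that $k=\dim(N\gamma)^{H_j}$.
Suspending $\phi$ gives a map $S^k\to S^{N\gamma}$ over~$X$ that is an equivalence on $H_j$-fixed points, just as in~\eqref{eq:section}.
\end{rmk}

\section{Desuspension}
\label{sec:desuspension}

If each $\phi_x$ were linear, the unit spheres in the orthogonal complements would form a sphere bundle over~$X$ of level $\geq j+1$.
But this would make $NF$ a trivial vector bundle, which its Pontryagin classes usually forbid.
In this section we construct a homotopical substitute for these complements.
We keep the notation of Proposition~\ref{sta:section} and put $u_i=\delta N(i-j)$.

\begin{cns}
Let
\[
E=\{(x,\omega)\in X\times\Map(D^k,S(N\gamma))\mid \omega|_{S^{k-1}}=\phi_x\}
\]
be the space of null-homotopies of the section.
The projection $E\to X$ is pulled back from the restriction map $\Map(D^k,S(N\gamma))\to\Map(S^{k-1},S(N\gamma))$.
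It therefore has the equivariant homotopy lifting property.
Evaluation defines maps from the joins
\begin{equation}
\label{eq:evaluation}
E_x*S^{k-1}\to S(N\gamma),
\end{equation}
continuously and equivariantly in~$x$.
\end{cns}

\begin{lem}
\label{sta:hemisphere}
Let $x\in X$ have isotropy group~$K$.
There are a $K$-representation~$W$ with $W\oplus\RR^k\cong N\gamma$ and a $K$-map $h\colon S(W)\to E_x$ with the following properties.
\begin{enumerate}[(a)]
\item The $G$-space $G\times_KS(W)$ has level $\geq j+1$.
\item Let $L\leq K$ be conjugate in~$G$ to $H_i$, where $i>j$.
Then $S(W)^L=S^{u_i-1}$ and the map $h^L$ is $(2u_i-3)$-connected.
Together with~\eqref{eq:evaluation} it induces an equivalence $S(W)^L*S^{k-1}\to S(N\gamma)^L$.
\end{enumerate}
\end{lem}
\begin{proof}
A homotopy of $\phi_x$ inside $S(N\gamma)^K$ changes $E_x$ by a $K$-homotopy equivalence, compatibly with~\eqref{eq:evaluation} up to homotopy.
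We may thus assume that $\phi_x$ comes from a linear isometric embedding $\lambda\colon\RR^k\to (N\gamma)^K$.
Let $W$ be the orthogonal complement of its image, and let $h(v)$ be the hemisphere
\[
t\mapsto\lambda(t)+\sqrt{1-|t|^2}\,v.
\]
The isotropy groups of $K$ on~$W$ are pointwise stabilizers of subspaces containing~$\gamma^K$.
If $K$ is conjugate to $H_j$ then $W^K=0$.
This proves~(a).

In~(b), the map $S(W)^L*S^{k-1}\to S(N\gamma)^L$ is a homeomorphism.
Hence $h^L$ is split injective on homology in degree $u_i-1$.
Its target is equivalent to $\Omega^kS^{u_i+k-1}$, so $h^L$ generates $\pi_{u_i-1}\cong\ZZ$.
The connectivity now follows from Freudenthal's theorem.
\end{proof}

The space $E$ is too large for us, and we want to keep only the bottom cell of each fibre.

\begin{prop}
\label{sta:desuspension}
There are a $G$-complex $X'$ of level $\geq j+1$ and a $G$-map $X'\to X$ such that for each $i>j$:
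\begin{enumerate}[(a)]
\item the map $(X'^{H_i})_{hG_i}\to(X^{H_i})_{hG_i}$ is, up to homotopy, a fibration with fibre $S^{u_i-1}$, stably equivalent to the sphere bundle associated with $N\KK^i$;
\item $X'^{H_i}\simeq X^{H_i}\times S^{u_i-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
We go through the cells of~$X$.
For a subcomplex $A$ we construct a $G$-complex~$A'$ of level $\geq j+1$ and a $G$-map $\psi\colon A'\to E|_A$ such that:
\begin{itemize}
\item[$(*)$] For $i>j$ and $x\in A^{H_i}$, the homotopy fibre of $A'^{H_i}\to A^{H_i}$ at~$x$ is equivalent to $S^{u_i-1}$, and its map to $E_x^{H_i}$ is $(2u_i-3)$-connected.
\end{itemize}
In particular $\psi^{H_i}$ is then $(2u_i-3)$-connected.
We start with $A=A'=\emptyset$.

Let $A_1=A\cup(G/K\times D^e)$.
The pullback of $E$ to $D^e$ is $K$-fibre homotopy trivial.
The map of Lemma~\ref{sta:hemisphere} at the centre therefore extends to a $G$-map
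\[
Y:=G\times_K(D^e\times S(W))\to E|_{A_1}
\]
covering the characteristic map of the cell.
Let $\alpha\colon\partial Y\to E|_A$ be its restriction to the boundary.

The closed $G$-manifold $\partial Y$ has level $\geq j+1$.
Its cells $G/H_i\times D^t$ satisfy
\[
t\leq(e-1)+(u_i-1)\leq 2u_i-3.
\]
So all obstructions to lifting $\alpha$ through $\psi$ up to $G$-homotopy vanish, cf.~\cite[II.2]{tD87}.
Choose a cellular lift $\alpha'\colon\partial Y\to A'$.
A homotopy $\psi\alpha'\simeq\alpha$ extends $\psi$ over the mapping cylinder, and then over
\[
A_1'=\Cyl(\alpha')\cup_{\partial Y}Y.
\]
The map $A_1'\to A_1$ is the map of homotopy pushouts induced by the commutative diagram
\[
\begin{array}{ccccc}
\Cyl(\alpha')&\longleftarrow&\partial Y&\longrightarrow&Y\\
\downarrow&&\downarrow&&\downarrow\\
A&\longleftarrow&G/K\times S^{e-1}&\longrightarrow&G/K\times D^e.
\end{array}
\]
Take $H_i$-fixed points.
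All vertical homotopy fibres are then spheres $S^{u_i-1}$, and they map to the fibres of $E^{H_i}$ by isomorphisms on $\pi_{u_i-1}$.
It follows that both squares are homotopy cartesian.
By Puppe's theorem~\cite{Pup74}, the map of homotopy pushouts has the same homotopy fibres as the vertical maps.
This proves $(*)$ for~$A_1$.

For $A=X$ we obtain~$X'$.
After passing to Borel constructions, $\psi$ and~\eqref{eq:evaluation} map the fibrewise join of the fibration in~(a) with $S^{k-1}$ to the sphere bundle of $N\KK^i$.
This is an equivalence on fibres, by Lemma~\ref{sta:hemisphere}, which proves~(a).
In particular the fibration is stably trivial over $X^{H_i}$.
As $u_i\geq\dim X+2$, Lemma~\ref{sta:period} gives~(b).
\end{proof}

\begin{cns}
\label{cns:tower}
Choose any $N_0\geq\dim G+17$, and let $X_0$ be a point and $X_1=S(N_0\gamma)$.
Suppose that $X_l$ has been constructed, of level $\geq l$, with $1\leq l<n$.
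Choose a multiple $N_l$ of $4\per(F)$, where $F$ is the bundle on its singular stratum, such that
\begin{equation}
\label{eq:growth}
N_l\geq\max(N_0,\,2\dim X_l+3).
\end{equation}
This is possible by Lemma~\ref{sta:period}.
Let $X_{l+1}=X_l'$ be given by Proposition~\ref{sta:desuspension} with $N=N_l$.
\end{cns}

\begin{cor}
\label{sta:tower}
The $G$-complex $X_j$ has level $\geq j$, and for $i\geq j$ we have
\[
X_j^{H_i}\simeq\prod_{l=0}^{j-1}S^{\delta N_l(i-l)-1}.
\]
In particular, $X_n$ is a free $G$-complex homotopy equivalent to a product of $n$ spheres.\qed
\end{cor}

\section{The singular stratum}
\label{sec:stratum}

To obtain a smooth action on a product of $j+1$ spheres, we will run the tower up to~$X_j$ and take the last step differently.
The plan is to thicken $X_j$ to a manifold whose singular stratum stays away from the boundary, and to act on that boundary.
The singular stratum should therefore be a closed manifold.
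In this section we come within finitely many points of that.

\begin{notn}
\label{notn:fixed-j}
From now on fix $1\leq j<n$.
Put $X=X_j$, $H=H_j$, and let $P$, $B$, $F$, $\ad$ be as in Construction~\ref{cns:stratum}.
Put
\[
a_0=N_0+\dots+N_{j-1},\qquad d=\sum_{l=0}^{j-1}\bigl(\delta N_l(j-l)-1\bigr)-\dim G_j.
\]
Then $d\geq16$.
Since $P$ is simply connected, $\pi_1B$ has order $2$ for $\KK=\RR$ and is trivial otherwise.
\end{notn}

\begin{rmk}
\label{rmk:poincare}
For a Poincar\'e complex~$Y$ let $\tau(Y)$ be the inverse of its Spivak fibration, taken modulo trivial summands.
We need two standard facts.
In a fibration of connected homotopy finite spaces, the total space is a Poincar\'e complex if and only if base and fibre are, and then the formal dimensions add~\cite{Got79}.
Moreover, if $Y'\to Y$ is a spherical fibration~$\xi$, or a bundle of closed manifolds with vertical tangent bundle~$\xi$, then $\tau(Y')=\tau(Y)+\xi$.
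The latter follows from the uniqueness of the Spivak fibration~\cite[\S\,3]{Wal67} by a fibrewise Pontryagin--Thom collapse.
\end{rmk}

\begin{lem}
\label{sta:spivak}
The space $B$ is a finite Poincar\'e complex of formal dimension~$d$, and $\tau(B)=aF-\ad$ for every $a\equiv a_0$ modulo $\per(F)$.
\end{lem}
\begin{proof}
Let $V$ be a closed free $G_j$-manifold that is $(\dim B)$-connected, for instance a large Stiefel manifold.
Put $Q_l=X_l^{H}\times_{G_j}V$ for $0\leq l\leq j$.
Then $Q_0=V/G_j$ is a closed manifold, and $Q_{l+1}\to Q_l$ is a spherical fibration stably equivalent to $S(N_lF)$.
So $Q_j$ is a Poincar\'e complex of dimension $d+\dim V$, with
\[
\tau(Q_j)=TQ_0+a_0F.
\]
On the other hand, $Q_j\to B$ is a bundle with fibre~$V$ and vertical tangent bundle $TQ_0\oplus\ad$.
Hence $B$ is a Poincar\'e complex of dimension~$d$, and $\tau(B)=a_0F-\ad$ after pulling back to~$Q_j$.
This bundle has a section, so the equality holds on~$B$.
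Adding a multiple of $\per(F)$ to~$a_0$ does not change the right-hand side.
\end{proof}

\begin{rmk}
\label{rmk:surgery}
Here is what we use from surgery theory~\cite{Bro72,Wal99}.
All fundamental groups have order at most~$2$, so that Whitehead torsion plays no role.
\begin{enumerate}[(a)]
\item Let $Y$ be a finite Poincar\'e complex and let $\xi$ be a virtual vector bundle representing~$\tau(Y)$.
Then there is a degree one normal map to~$Y$ from a closed manifold whose stable tangent bundle is identified with the pullback of~$\xi$.
\item A degree one normal map of dimension $d\geq5$ which is a homotopy equivalence on the boundary has an obstruction in $L_d(\pi_1,w)$.
It vanishes if and only if the map is normally bordant, relative to the boundary, to a homotopy equivalence.
The obstruction is additive and bordism invariant~\cite[Theorem~3.2 and \S\,9]{Wal99}.
\item For $d$ even, $L_d(1)$ is cyclic, detected by one eighth of the signature or by the Arf invariant.
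For either orientation character $w$, we have $L_1(\ZZ/2,w)=0$, and $L_2(1)\to L_2(\ZZ/2,w)$ is bijective.
For trivial~$w$, the group $L_0(\ZZ/2)$ is detected by the signature together with that of the double cover~\cite[Theorem~13A.1]{Wal99}.
\end{enumerate}
\end{rmk}

\begin{exa}
\label{exa:brieskorn}
For $m\geq8$ consider the polynomial on $\CC^{m+1}$ given by
\[
f_m=
\begin{cases}
z_0^5+z_1^3+z_2^2+\dots+z_m^2&:m\text{ even}\\
z_0^3+z_1^2+z_2^2+\dots+z_m^2&:m\text{ odd.}
\end{cases}
\]
The set $C_m=\{f_m=0,\ |z|\leq1\}$ is the cone on its boundary~$\Sigma_m$.
The same $\Sigma_m$ bounds the Milnor fibre $\Phi_m=\{f_m=t,\ |z|\leq 1\}$, for small $t\neq0$.
Both $\Phi_m$ and $C_m\smallsetminus 0$ carry the \emph{Milnor framing} $T\oplus\CC\cong\CC^{m+1}$ given by~$df_m$, and these agree on~$\Sigma_m$.

By~\cite{Bri66,HM68}, the manifold $\Sigma_m$ is a homotopy sphere, and $\Phi_m$ has signature $\pm8$ ($m$ even) or Arf invariant~$1$ ($m$ odd).
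So the normal map $(\Phi_m,\Sigma_m)\to(D^{2m},S^{2m-1})$ generates $L_{2m}(1)$.
Observe that adding $2t$ squares of new variables to~$f_m$ gives $f_{m+2t}$.
\end{exa}

\begin{notn}
\label{notn:cases}
We are still free to choose the residue of $N_0$ modulo~$4$.
If $\KK\neq\RR$ then $d$ is even.
If $\KK=\RR$ then
\[
d\equiv jN_0-j(j+1)/2\pmod 4.
\]
We distinguish three cases.
\begin{enumerate}[(I)]
\item If $\KK=\RR$ and $4\nmid j$, choose $N_0$ so that $d\equiv1\pmod4$.
\item If $\KK=\RR$ and $8\mid j$, choose $N_0$ odd. Here $d\equiv0\pmod 4$.
\item Otherwise choose $N_0\equiv j\pmod4$.
Here either $\KK\neq\RR$, or $j\equiv4\pmod 8$ and $d\equiv2\pmod4$.
\end{enumerate}
Put $c=\dim X$.
Choose a multiple $N_j\geq N_0$ of $4\per(F)$ so large that
\begin{equation}
\label{eq:a}
a:=a_0+N_j>3c+\dim G+n+5.
\end{equation}
In case~(III) we write $d=2m$.
In that case $4$ divides $a-j$, and $G_j$ contains a circle.
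\end{notn}

\begin{prop}
\label{sta:stratum}
There is a compact $d$-manifold $B^\circ$, closed in cases \textup{(I)} and \textup{(II)} and with boundary finitely many copies of $\Sigma_m$ in case~\textup{(III)}, with the following property.
Let $B'$ be obtained by attaching a cone $C_m$ to each boundary component.
Then there are
\begin{enumerate}[(a)]
\item a homotopy equivalence $g\colon B'\to B$ that is constant on each cone, and
\item a stable isomorphism $TB'\cong g^*(aF-\ad)$ away from the vertices, which on each cone is the Milnor framing followed by a constant isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{sta:spivak} there is a degree one normal map $B_1\to B$ with $TB_1$ stably pulled back from $aF-\ad$.
Let $\theta$ be its obstruction.
In cases (I) and~(II) it suffices to show $\theta=0$.
In case~(I) the obstruction group is zero.

In case~(II) we have $w_1(\ad)=(j-1)w_1(F)$, so that $w_1(B)=(a+j-1)w_1(F)=0$.
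The double cover $\tilde B=P/\SO(j)$ fibres, up to homotopy, over
\[
Q=(X_{j-1}^H)_{h\SO(j)}
\]
with fibre $S^{N_{j-1}-1}$.
The group $\OO(j)$ acts on $X_{j-1}^H$ with isotropy groups of order at most~$2$.
Hence the rational cohomology of $Q$ vanishes above $c'=\dim X_{j-1}$.
The formula for~$d$ gives $N_{j-1}-1\leq d\leq N_{j-1}-1+c'$, and so~\eqref{eq:growth} yields
\[
c'<d/2<N_{j-1}-1.
\]
By the Gysin sequence $H^{d/2}(\tilde B;\QQ)=0$.
Thus $B$ and $\tilde B$ have signature zero.
On $\tilde B$ the $L$-class of $aF-\ad$ comes from~$Q$, so it vanishes in degree~$d$.
By the signature theorem, $B_1$ and its double cover have signature zero as well.
We conclude that $\theta=0$.

In case~(III) the element $\theta$ comes from $L_d(1)$.
By~\cite[Theorem~2.4]{Wal67} we may remove open $d$-discs from the Poincar\'e complex~$B$.
Take the interior connected sum of $B_1\to B$ with copies of $\Phi_m\to D^d$, choosing their number and orientation so as to cancel~$\theta$.
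The target becomes $B$ with some open discs removed, and the map is a homotopy equivalence on the boundary.
Surgery in the interior turns it into a homotopy equivalence of pairs, with source~$B^\circ$.
Extend it over the cones and deform it to be constant there.
This gives~(a).

Along $\partial B^\circ$ the tangential data is still the Milnor framing of~$\Phi_m$.
It differs from that of the attached cone by the reflection in the collar direction.
After adding a trivial line, this reflection is homotopic to the reflection in that line, which is constant.
This gives~(b).
\end{proof}

\section{Thickening}
\label{sec:thickening}

We keep Conventions~\ref{notn:fixed-j} and~\ref{notn:cases}.
In this section we thicken $X$, starting from~$B'$, and identify the boundary.
By a \emph{framing} of a $G$-manifold~$M$ we mean an isomorphism of $G$-vector bundles
\[
TM\oplus\RR^b\cong M\times(a\gamma\oplus\RR^{b'})
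\]
for some $b,b'$.
In cases (I) and~(II) there are no cones, and everything said about them should be ignored.

\begin{cns}
\label{cns:local}
We first thicken the cone~$C_m$.
Let $\Lambda$ be the complexification of the real $H$-representation $\frac{a-j}{2}\gamma_j$, so that $\Lambda\cong(a-j)\gamma_j$ over~$\RR$.
The inner product extends to an $H$-invariant non-degenerate complex quadratic form~$q$ on~$\Lambda$.
For small $\epsilon>0$ put
\[
Z=\{(z,v)\in\CC^{m+1}\times\Lambda\mid f_m(z)+q(v)=0,\ |z|\leq1,\ |v|\leq\epsilon\}.
\]
This $H$-space is smooth away from the origin and has fixed set~$C_m$.
The equation is weighted homogeneous, so $Z$ is equivariantly the cone on~$\partial Z$, and $\partial Z$ is the link of the singularity.

The boundary has two faces.
Since $0$ is a regular value of $f_m$ on the unit sphere, the face $|z|=1$ is $H$-diffeomorphic to $\Sigma_m\times D(\Lambda)$.
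We denote the face $|v|=\epsilon$ by~$Z_+$.
Away from the origin, the differential of $f_m+q$ gives an $H$-isomorphism
\begin{equation}
\label{eq:local-framing}
TZ\oplus\CC\cong\CC^{m+1}\oplus\Lambda.
\end{equation}
Along $C_m\smallsetminus0$ it is the sum of the Milnor framing and the identity of~$\Lambda$.

Let $L\leq H$ be conjugate to some~$H_i$.
Because $4$ divides $a-j$, the complex dimension of $\Lambda^L$ is even.
By Example~\ref{exa:brieskorn}, $(\partial Z)^L$ is therefore a homotopy sphere.
In particular $Z$ is a topological disc.
\end{cns}

\begin{cns}
\label{cns:D0}
Choose a $\KK$-vector bundle $F^\perp$ on~$B$ with $F\oplus F^\perp\cong\KK^a$, and consider the $H$-vector bundle $\nu=g^*\Hom_\KK(F^\perp,\gamma_j)$ on~$B'$.
On each cone it is constant, and we identify its fibre with~$\Lambda$.
Attach one copy of $Z$ for each cone, along $\Sigma_m\times D(\Lambda)$, to form the $H$-space
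\[
\Theta=D(\nu|_{B^\circ})\cup\coprod Z.
\]
It has an $H$-invariant map to~$B$ that extends~$g$ and is constant on each~$Z$.
Give the principal bundle $P\times_B\Theta$ a smooth structure away from the vertices, equal to the product structure over each~$Z$, and put
\[
M_0=G\times_{G_j\times H}(P\times_B\Theta).
\]
Each copy of $Z$ contributes a piece $G\times_HZ$ to~$M_0$.
Thus $M_0$ is a compact topological manifold, smooth away from finitely many interior orbits.
Its boundary is a smooth $G$-manifold.
\end{cns}

\begin{defn}
\label{defn:thickening}
Let $A\subseteq X$ be a subcomplex containing~$GP$.
A \emph{thickening} of~$A$ is a $G$-space $M$, obtained from $M_0$ by attaching finitely many smooth equivariant handles, together with a $G$-homotopy equivalence $M\to A$, such that:
\begin{enumerate}[(a)]
\item the smooth part of $M$ is framed;
\item $\partial M$ has level $\geq j+1$;
\item $(\partial M)^{H_i}\to M^{H_i}$ is $(c+1)$-connected for every $i>j$.
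\end{enumerate}
\end{defn}

As $M^H$ has dimension $d+\dim G_j$, the framing forces
\begin{equation}
\label{eq:dimensions}
\dim M^{H_i}=d+\dim G_j+\delta a(i-j)\qquad(i\geq j).
\end{equation}

\begin{lem}
\label{sta:M0}
The space $M_0$ is a thickening of~$GP$.
\end{lem}
\begin{proof}
The inclusion $B'\to\Theta$ is an $H$-homotopy equivalence, and hence so is $\Theta\to B$.
It follows that $M_0\to GP$ is a $G$-homotopy equivalence.

Next we construct the framing.
Proposition~\ref{sta:stratum}(b) and~\eqref{eq:local-framing} match along~$\Sigma_m$, and hence up to homotopy along $\Sigma_m\times D(\Lambda)$.
They give an $H$-isomorphism $T\Theta\oplus\ad\cong aF\oplus\nu$ away from the vertices, up to trivial summands~$\RR^b$.
By~\eqref{eq:lie}, the restriction of $TM_0$ to $P\times_B\Theta$ is
\[
T\Theta\oplus\ad\oplus\Hom_\KK(F,\gamma_j).
\]
Up to trivial summands this is isomorphic to
\[
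aF\oplus\Hom_\KK(F^\perp\oplus F,\gamma_j)\cong a\KK^j\oplus a\gamma_j=a\gamma,
\]
equivariantly for $G_j\times H$.
Inducing up to~$G$ gives~(a).

A point of $\partial\Theta$ has the same isotropy group as a non-zero vector in $(a-j)\gamma_j$.
This gives~(b).

For~(c), note that $M_0^{H_i}$ fibres over the $H_i$-fixed set of $G/(G_j\times H)$.
Since $G_j$ acts freely on~$P$, the non-empty fibres are of the form $P\times_B\Theta^L$ with $L\leq H$ conjugate to~$H_i$.
So it is enough to consider $(\partial\Theta)^L\to\Theta^L$.
This is the map of homotopy pushouts induced by
\[
S(\nu^L|_{B^\circ})\to D(\nu^L|_{B^\circ}),\qquad \Sigma_m\times S(\Lambda^L)\to\Sigma_m\times D(\Lambda^L),\qquad Z_+^L\to Z^L.
\]
The first two are $(a-j-1)$-connected since $\nu^L$ has rank at least $a-j$.
So is the third: $Z^L$ is contractible, and $Z_+^L$ is the complement in the homotopy sphere $(\partial Z)^L$ of a tubular neighbourhood of~$\Sigma_m$, which has codimension at least $a-j$.
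We conclude with~\eqref{eq:a}.
\end{proof}

\begin{prop}
\label{sta:thickening}
The complex $X$ has a thickening~$M$ whose framing extends that of~$M_0$.
\end{prop}
\begin{proof}
Suppose $M$ is a thickening of~$A$, and let $A_1=A\cup(G/K\times D^e)$ with $K=H_i$, $i>j$ and $e\leq c$.
We produce a thickening of~$A_1$ by attaching one handle.

The attaching map of the cell corresponds to a map $S^{e-1}\to M^K$.
By Definition~\ref{defn:thickening}(c) we may push it into $(\partial M)^K$.
By~\eqref{eq:dimensions}, the points of $(\partial M)^K$ with isotropy larger than~$K$ form a finite union of submanifolds of codimension at least $a-\dim G>c$.
On their complement $G_i$ acts freely, and the quotient has dimension at least $a-1-\dim G>2c$.
By general position we may thus assume that the attaching map is an embedding
\[
G/K\times S^{e-1}\hookrightarrow\partial M.
\]

Let $\mu$ be its normal bundle restricted to $S^{e-1}$.
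Identify the sum of $TS^{e-1}$ and the collar direction with $TD^e|_{S^{e-1}}=\RR^e$.
The framing is then an isomorphism of $K$-vector bundles $R_1\oplus\mu\cong R_2$, with the constant representations
\[
R_1=\mathfrak{g}/\mathfrak{h}_i\oplus\RR^{e+b},\qquad R_2=a\gamma\oplus\RR^{b'}.
\]
By~\eqref{eq:lie} we have $R_2\cong R_1\oplus R$, where
\[
R=(a-i)\gamma_i\oplus\RR^t,\qquad t=\dim M^K-\dim G_i-e.
\]
Both $a-i$ and $t$ exceed $c+2$.
The space of $K$-linear embeddings $R_1\to R_2$ is equivalent to a product of Stiefel manifolds, one for each isotypic component, and is therefore $c$-connected.
So the family of embeddings over $S^{e-1}$ extends over~$D^e$.
The cokernel of the extension is a $K$-vector bundle on a disc, hence isomorphic to $D^e\times R$.
This trivializes~$\mu$.
Attach the handle
\[
G\times_K(D^e\times D(R))
\]
using that trivialization, and call the result~$M_1$.
By construction the framing extends to~$M_1$, and $M\to A$ extends to a $G$-homotopy equivalence $M_1\to A_1$.
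The handle has level $\geq i$, so~(b) persists.

It remains to check~(c).
Let $\partial^-M$ be the complement in $\partial M$ of the open attaching region.
The inclusion $\partial M_1\to M_1$ is the map of homotopy pushouts induced by $\partial^-M\to M$ and by the maps
\[
G\times_K(Y\times S(R))\to G\times_K(Y\times D(R)),\qquad Y\in\{S^{e-1},D^e\}.
\]
Since $\dim R^K=t>c+2$, the latter are $(c+1)$-connected on all fixed sets.
By general position the same holds for $\partial^-M\to\partial M$.
So (c) for~$M$ implies (c) for~$M_1$.
\end{proof}

We now forget the action.
By Corollary~\ref{sta:tower}, the thickening $M$ of~$X$ is homotopy equivalent to
\[
\Pi=\prod_{l=0}^{j-1}S^{\delta N_l(n-l)-1}.
\]
To identify its boundary we have to get rid of the singular orbits.

\begin{lem}
\label{sta:smoothing}
The manifold $\partial M$ bounds a compact stably parallelizable manifold homotopy equivalent to~$\Pi$.
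\end{lem}
\begin{proof}
If there are no cones then $M$ itself will do.
So we are in case~(III).
Let $C\subseteq Z$ be a small conical neighbourhood of the vertex, and let $\Psi$ be the corresponding Milnor fibre of $f_m+q$.
This is a smooth $H$-manifold with $\partial\Psi=\partial C$, and~\eqref{eq:local-framing} extends over it.
Collapsing the complement of a collar gives an $H$-map $\Psi\to C$.

Replace each $G\times_HC$ in~$M$ by $G\times_H\Psi$.
The result is a smooth framed manifold~$\tilde M$ with a degree one normal map $\tilde M\to M$ that is the identity on the boundary.
Since $M$ is simply connected, it suffices to show that the obstruction in $L_*(1)$ vanishes.
By additivity it is a sum of obstructions of the pieces
\[
\kappa\colon G\times_H\Psi\to G\times_HC.
\]

Consider the normal data of~$\kappa$.
From~\eqref{eq:local-framing} we get an isomorphism
\begin{equation}
\label{eq:normal-data}
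T(G\times_H\Psi)\oplus\CC\cong\kappa^*\xi,
\end{equation}
where $\xi$ is pulled back from the bundle $G\times_H(\mathfrak{g}/\mathfrak{h}_j\oplus\CC^{m+1}\oplus\Lambda)$ on $G/H$.
Our framing is~\eqref{eq:normal-data} followed by a stable trivialization of~$\xi$, because the isomorphism in Proposition~\ref{sta:stratum}(b) is constant.
That trivialization lives on the target and does not affect the obstruction.

Now choose a circle $\TT\leq G_j$.
It commutes with~$H$, and so acts freely on the source and target of~$\kappa$ by right translation on~$G$.
Both $\kappa$ and~\eqref{eq:normal-data} are $\TT$-equivariant.
Hence $\kappa$ is the circle bundle over an oriented normal map $\kappa/\TT$, which is a diffeomorphism on the boundary.
The associated map of disc bundles is an oriented normal map whose boundary is the union of~$\kappa$ and a diffeomorphism.
By bordism invariance, the obstruction of $\kappa$ in $L_*(1)$ is zero.
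\end{proof}

\begin{prop}
\label{sta:boundary}
The manifold $\partial M$ is diffeomorphic to $\Pi\times S^{\delta N_j(n-j)-1}$.
\end{prop}
\begin{proof}
Let $M'$ be the manifold of Lemma~\ref{sta:smoothing}.
By~\eqref{eq:dimensions},
\[
\dim M'-\dim\Pi=\delta(a-a_0)(n-j)=\delta N_j(n-j).
\]
We also have $\dim M'\geq a>2\dim\Pi+5$, because $\dim\Pi\leq c$.
So a homotopy equivalence $\Pi\to M'$ can be chosen to be an embedding into the interior.
Its normal bundle is stably trivial and has rank larger than $\dim\Pi$, hence is trivial.

Remove an open tubular neighbourhood of~$\Pi$.
This leaves a cobordism between $\Pi\times S^{\delta N_j(n-j)-1}$ and $\partial M$.
The cobordism is simply connected by general position, and $\partial M$ is simply connected by Definition~\ref{defn:thickening}(c) with $i=n$.
By excision, its homology relative to the first end vanishes.
The $h$-cobordism theorem finishes the proof.
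\end{proof}

\section{Free actions}
\label{sec:free}

It remains to collect what we have proved.

\begin{thrm}
\label{sta:main}
Let $G$ be $\OO(n)$, $\UU(n)$ or $\Sp(n)$, acting on $\KK^n$, and let $1\leq r\leq n$.
There are arbitrarily large integers $N_0,\dots,N_{r-1}$ and a smooth action of~$G$ on
\[
S^{\delta N_0n-1}\times S^{\delta N_1(n-1)-1}\times\dots\times S^{\delta N_{r-1}(n-r+1)-1}
\]
such that every isotropy group is the pointwise stabilizer of a $\KK$-subspace of dimension at least~$r$.
\end{thrm}
\begin{proof}
For $r=1$ take $S(N_0\gamma)$.
Otherwise put $j=r-1$, choose $N_0$ as in Convention~\ref{notn:cases}, and let $M$ be the thickening of $X_j$ from Proposition~\ref{sta:thickening}.
The $G$-manifold $\partial M$ has level $\geq r$.
It is diffeomorphic to the stated product by Proposition~\ref{sta:boundary}.
\end{proof}

\begin{cor}
\label{sta:fixity}
Let $\Gamma$ be a compact Lie group with a faithful representation over $\RR$, $\CC$ or~$\HH$ of fixity~$f$, where dimensions are counted over that division algebra.
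Then $\Gamma$ acts freely and smoothly on a product of $f+1$ spheres.
Over $\CC$ and~$\HH$, every element of $\Gamma$ acts by a diffeomorphism isotopic to the identity.
\end{cor}
\begin{proof}
Embed $\Gamma$ in~$G$ by the representation and apply Theorem~\ref{sta:main} with $r=f+1$.
No non-identity element of $\Gamma$ fixes a subspace of dimension~$r$, so $\Gamma$ acts freely.
The last claim holds because $\UU(n)$ and $\Sp(n)$ are connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sta:intro}]
The standard representations of the five groups all have fixity $n-1$.
Every compact Lie group embeds in a unitary group.
Now apply Corollary~\ref{sta:fixity}.
\end{proof}

\begin{rmk}
The number of spheres in Theorem~\ref{sta:intro} cannot be lowered.
The groups $\UU(n)$, $\Sp(n)$ and $\SU(n+1)$ contain a torus of rank~$n$, and such a torus does not act freely on a product of fewer than $n$ spheres~\cite{AH78}.
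The groups $\OO(n)$ and $\SO(n+1)$ contain $(\ZZ/2)^n$, for which the same bound is proved in the recent preprint of VandeBogert~\cite[Corollary~D]{Van26}.
That preprint is used only in this remark.
\end{rmk}

\begin{exa}
Let $S$ be any permutation group on $n$ letters and let $p$ be a prime.
The wreath product $\ZZ/p\wr S$ lies in $\UU(n)$ and has rank~$n$.
It therefore acts freely, smoothly and homologically trivially on a product of as many spheres as its rank.
Moreover, one and the same product of spheres serves for all $p$ and~$S$.
\end{exa}

\begin{exa}
The spheres in Theorem~\ref{sta:main} can be taken as highly connected as one likes.
So for any compact Lie group~$\Gamma$, every principal $\Gamma$-bundle over a finite complex is pulled back from a smooth one whose total space is a product of spheres.
\end{exa}

\begin{rmk}
We have made no attempt to find the possible dimensions of the spheres, and ours are very large.
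For $\KK=\RR$, already $N_1$ is a multiple of the period of the tautological bundle on $\RR P^{N_0-1}$, which grows exponentially with~$N_0$.
Some constraints are unavoidable, by~\cite{Oli79,RSY}.
Nor do we determine the least number of spheres for an arbitrary compact Lie group: in that generality Corollary~\ref{sta:fixity} is only an upper bound.
\end{rmk}

\end{document}
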